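\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\interior}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Contractibility of the space of two-convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of two-convex embedded $n$-spheres in $\R^{n+1}$ is contractible for every $n\geq 2$, as conjectured by Buzano, Haslhofer and Hershkovits. The result holds for every convex curvature cone lying between convexity and two-convexity and, when $n\geq 3$, extends to immersed spheres. The contraction runs along the level sets of a smoothed extremal function. Unlike a curvature flow, it never pinches a neck.
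\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected hypersurface of $\R^{n+1}$, $n\geq2$, with unit normal $\nu$ and principal curvatures $\kappa_1\leq\dots\leq\kappa_n$. When $M$ is embedded, $\nu$ points outwards. Write $\Gamma_+$ for the positive cone of $\R^n$ and
\[
\Gamma_2:=\{z\in\R^n: z_i+z_j>0\ \text{ for all } i\neq j\}
\]
for the two-convex cone. Throughout the paper, $\Gamma$ is an open, symmetric, convex cone satisfying
\[
\Gamma_+\subset\Gamma\subset\Gamma_2\,,
\]
and $M$ is called \emph{$\Gamma$-convex} if $\kappa=(\kappa_1,\dots,\kappa_n)$ takes values in $\Gamma$. Such hypersurfaces are the initial data for the two-convex theory of the flows
\begin{equation}\label{eq:CF}\tag{CF}
\partial_tX=-f(\kappa)\nu\,,
\end{equation}
where the speed $f:\Gamma\to\R_+$ is symmetric, increasing and one-homogeneous. Our subject is the topology of this space of initial data.

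\subsection{Curvature flows and topology}

For convex hypersurfaces, the mean curvature flow \cite{Hu84} and many of its nonlinear relatives \cite{An94} end in a round point. Two-convex hypersurfaces may pinch a neck first. This is controlled by cylindrical estimates, proved by Huisken and Sinestrari for the mean curvature flow \cite{HS09}, by Brendle and Huisken for the two-harmonic mean curvature flow \cite{BH17}, and by Langford and Lynch for general uniformly elliptic concave speeds \cite{LL}. A large class of the resulting singularity models was classified in \cite{CLV}.

The principal geometric application of these estimates is the construction of flows with surgery \cite{HS09,BH16,BH17,HK17}, which show that a two-convex hypersurface bounds a handlebody. Buzano, Haslhofer and Hershkovits \cite{BHH} refined the surgery procedure to prove that the space of two-convex embedded spheres is path-connected. They conjectured that it is contractible in every dimension.

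The conjecture is the two-convex counterpart of the Smale conjecture, proved by Hatcher \cite{Hat}, that the space of all embedded spheres in $\R^3$ is contractible. Hatcher's theorem does not settle the case $n=2$, since it gives no control on curvature. The obstacle to a proof by \eqref{eq:CF} is that surgeries do not depend continuously on the initial hypersurface. For three-dimensional metrics of positive scalar curvature, the analogous step from connectedness \cite{Ma} to contractibility required the theory of singular Ricci flows \cite{BK}. We know of no earlier result on the higher homotopy groups of the space of two-convex spheres.

\subsection{The space of two-convex spheres}

Denote by $\mathcal S_\Gamma$ the set of smooth, embedded, $\Gamma$-convex hypersurfaces of $\R^{n+1}$ which are diffeomorphic to $S^n$, equipped with the $C^\infty$ topology. The case $\Gamma=\Gamma_2$ of our main result is the conjecture.

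\begin{theorem}\label{thm:main}
For every $n\geq 2$ and every open, symmetric, convex cone $\Gamma$ with $\Gamma_+\subset\Gamma\subset\Gamma_2$, the space $\mathcal S_\Gamma$ is contractible.
\end{theorem}

\begin{remark}\mbox{}
\begin{itemize}
\item[--] Taking $n=2$ and $\Gamma=\Gamma_2$, the space of mean convex embedded spheres in $\R^3$ is contractible.
\item[--] The G\aa rding cone $\{\sigma_1,\dots,\sigma_{n-1}>0\}$ is admissible. In particular, the space of embedded three-spheres of positive scalar curvature in $\R^4$ is contractible.
\item[--] The proof uses neither curvature flows nor Hatcher's theorem. It therefore also gives a new proof of the connectedness theorem of \cite{BHH}.
\end{itemize}
\end{remark}

We deduce Theorem \ref{thm:main} from a stronger statement: the enclosed regions can be foliated by $\Gamma$-convex spheres, continuously in any compact family. Here and below, $B_r$ is the open ball of radius $r$ about the origin.

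\begin{theorem}\label{thm:foliation}
Let $P$ be a compact metric space and $s\mapsto M_s$ a continuous map from $P$ to $\mathcal S_\Gamma$. Suppose that the compact region $K_s$ bounded by $M_s$ contains the origin in its interior for every $s$. Then there are constants $r_0>0$, $c_0<0$, $c_1>0$ and functions $u_s\in C^\infty(\R^{n+1})$, depending continuously on $s$, such that
\begin{enumerate}
\item $K_s=\{u_s\leq0\}$ and $M_s=\{u_s=0\}$;
\item at each point of $K_s$, the restriction of $D^2u_s$ to any hyperplane has its eigenvalue $n$-tuple in $\Gamma$;
\item $u_s(x)=c_0+c_1|x|^2$ on $\overline B_{r_0}\subset\interior K_s$, and $\nabla u_s\neq0$ on $K_s\setminus\{0\}$.
\end{enumerate}
\end{theorem}

The existence of functions satisfying (1) and (2) is classical \cite{Sha,Wu,HL}. The content of the theorem is that all critical points but one can be removed, simultaneously for all $s$. For a single mean convex three-ball, smooth mean convex foliations were constructed by Haslhofer and Ketover \cite{HKe} using surgery.

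\subsection{Immersed spheres}

When $n\geq3$, embeddedness is not needed. Let $\mathcal I_\Gamma$ be the space of smooth immersions $S^n\to\R^{n+1}$ which are $\Gamma$-convex for one of the two choices of normal, and let $\mathcal E_\Gamma\subset\mathcal I_\Gamma$ consist of the embeddings. Both contain $\Diff(S^n)$, viewed as the set of parametrisations of the unit sphere.

\begin{theorem}\label{thm:immersed}
The inclusion $\Diff(S^n)\subset\mathcal E_\Gamma$ is a homotopy equivalence for every $n\geq2$. If $n\geq3$, then so is the inclusion $\Diff(S^n)\subset\mathcal I_\Gamma$.
\end{theorem}

We do not treat curved ambient spaces or hypersurfaces of higher genus (see \cite{BHHtori} for the path components of the space of two-convex tori).

\subsection{An extremal function in place of the flow}

The model for our argument is the Green function of a simply connected plane domain. Its critical points can only be saddles, and counting indices shows that there are none.

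We take the largest semiconvex function which satisfies a weak form of (2), vanishes on $M_s$ and is at most $-1$ at the origin. The construction imitates the pluricomplex Green function \cite{Le,Kl}, and uses the $p$-plurisubharmonic functions studied by Harvey and Lawson \cite{HL}. Being canonical, this function depends continuously on $s$. By maximality, it has no strict local minimum away from the origin, even after a linear function is subtracted. By two-convexity, every other non-degenerate critical point has index one. The difficulty lies in the degenerate critical points, since the function solves only a degenerate elliptic equation and need not be differentiable. We exclude them by showing that, because the total degree is zero, the Moreau envelope of the function is \emph{convex} wherever its gradient is small.

\section{Preliminaries}\label{sec:prelim}

Set $N:=n+1$, and denote the eigenvalues of a symmetric $N\times N$ matrix $Q$ by $\lambda_1(Q)\leq\dots\leq\lambda_N(Q)$. Define
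\[
\C:=\{Q: \text{the eigenvalue $n$-tuple of $Q|_W$ is in $\Gamma$ for all hyperplanes }W\}\,.
\]
The symmetric $n\times n$ matrices with eigenvalues in $\Gamma$ form an open convex cone \cite{Da}. Hence $\C$ is an open convex cone containing the positive definite matrices, and $\C+\overline\C\subset\C$. Since $\Gamma+\overline\Gamma_+\subset\Gamma$, eigenvalue interlacing shows that $Q\in\C$ if and only if $(\lambda_1,\dots,\lambda_n)\in\Gamma$. In particular,
\begin{equation}\label{eq:twoconvex}
\lambda_1(Q)+\lambda_2(Q)\geq0\quad\text{and}\quad\tr Q\geq0\qquad\text{for all }Q\in\overline\C\,.
\end{equation}
If $D^2u\in\C$, then the regular level sets of $u$ are $\Gamma$-convex, because their second fundamental form is the restriction of $D^2u/|\nabla u|$ to the tangent plane.

For $\theta>0$, let $\varphi_\theta$ be a smooth, even, convex function with $\varphi_\theta(t)=|t|$ for $|t|\geq\theta$. The regularised maximum
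\[
m_\theta(u,w):=\tfrac12\big(u+w+\varphi_\theta(u-w)\big)
\]
lies between $\max\{u,w\}$ and $\max\{u,w\}+\frac{\theta}{2}$, and equals $\max\{u,w\}$ wherever $|u-w|\geq\theta$. If $u$ and $w$ are smooth then, for some function $\alpha$ with values in $[0,1]$,
\begin{equation}\label{eq:regmax}
\begin{split}
\nabla m_\theta(u,w)&=\alpha\nabla u+(1-\alpha)\nabla w\,,\\
D^2m_\theta(u,w)&\geq\alpha D^2u+(1-\alpha)D^2w\,.
\end{split}
\end{equation}
So $m_\theta$ preserves each of the conditions $D^2u\in\C$ and $D^2u\in\overline\C$.

We call a continuous function $w$ on an open set $U$ \emph{$\C$-subharmonic} if $\int w\,D^2\phi\in\overline\C$ for every non-negative $\phi\in C_c^\infty(U)$. This property is local and is preserved by locally uniform limits. It implies that $D^2(w*\phi_\varepsilon)\in\overline\C$ at distance greater than $\varepsilon$ from the complement of $U$, where $\phi_\varepsilon$ is a standard mollifier. Mollifying and applying \eqref{eq:regmax} shows that the maximum of two $\C$-subharmonic functions is $\C$-subharmonic. Convex functions are $\C$-subharmonic, and $\C$-subharmonic functions are subharmonic by \eqref{eq:twoconvex}.

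A function $w$ on $\R^N$ is \emph{$L$-semiconvex} if $w+\frac L2|x|^2$ is convex. Its subdifferential at $x$ is the non-empty set
\[
\partial w(x):=\big\{\xi: w(y)\geq w(x)+\xi\cdot(y-x)-\tfrac L2|y-x|^2\ \text{ for all }y\big\}\,.
\]
Taking $|y-x|=1$ shows that $|\xi|\leq2\sup|w|+\frac L2$, so uniformly bounded $L$-semiconvex functions are uniformly Lipschitz. We shall often use the following immediate consequence of the definition: if $L$-semiconvex functions $w_i$ converge locally uniformly to $w$, then
\begin{equation}\label{eq:closed}
x_i\to x\,,\quad\xi_i\in\partial w_i(x_i)\,,\quad\xi_i\to\xi\qquad\Longrightarrow\qquad\xi\in\partial w(x)\,.
\end{equation}

From now until the proof of Theorem \ref{thm:foliation} is complete, $M_s$ and $K_s$ are as in that theorem. We begin with the standard construction of defining functions (cf. \cite{Sha,HL}).

\begin{lemma}\label{lem:defining}
There are functions $\rho_s\in C^\infty(\R^N)$, depending continuously on $s$ and equal to $2$ outside a fixed ball, such that
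\begin{itemize}
\item[--] $K_s=\{\rho_s\leq0\}$, $M_s=\{\rho_s=0\}$ and $\rho_s(0)<-1$,
\item[--] $\nabla\rho_s\neq0$ on $\{|\rho_s|\leq1\}$, and
\item[--] $D^2\rho_s\in\C$ on $\{\rho_s\leq1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d_s$ be the signed distance to $M_s$, negative inside, and let $\Lambda$ exceed all principal curvatures of all the $M_s$. Along $M_s$, the Hessian of $d_s+\frac\Lambda2d_s^2$ has eigenvalues $\kappa_1,\dots,\kappa_n,\Lambda$, so it lies in $\C$. By compactness, there is $\delta\in(0,\Lambda^{-1})$ such that $d_s(0)<-\delta$ and, on $\{|d_s|\leq\delta\}$, the function
\[
\zeta_s:=\tfrac{12}{\delta}\big(d_s+\tfrac\Lambda2d_s^2\big)
\]
is smooth with $\nabla\zeta_s\neq0$ and $D^2\zeta_s\in\C$. Note that $\zeta_s<-6$ where $d_s=-\delta$ and $\zeta_s>12$ where $d_s=\delta$.

Choose $\varepsilon>0$ so that $q:=\varepsilon|x|^2-5\leq-4$ on every set $\{d_s\leq\delta\}$. The function $m_1(\zeta_s,q)$ equals $q$ near $\{d_s=-\delta\}$, and we extend it inwards by $q$. It equals $\zeta_s$ where $\zeta_s\geq-3$ and is less than $-2$ elsewhere. Now compose it with a smooth non-decreasing function which is the identity on $(-\infty,\frac32]$ and equals $2$ on $[3,\infty)$, and extend the result outwards by $2$.
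\end{proof}

\section{The extremal function}\label{sec:extremal}

Fix $L>0$ such that every $\rho_s$ is $L$-semiconvex. Let $\mathcal A_s$ be the set of functions $w:\R^N\to\R$ such that
\begin{enumerate}
\item[(A1)] $w$ is $L$-semiconvex,
\item[(A2)] $w$ is $\C$-subharmonic on $\{\rho_s<1\}$, and
\item[(A3)] $\rho_s\leq w\leq\max\{\rho_s,0\}$ and $w(0)\leq-1$.
\end{enumerate}
This set contains $\rho_s$, and its elements agree with $\rho_s$ outside the interior of $K_s$. They have a common Lipschitz constant $L'$, independent of $s$. Thus $\mathcal A_s$ is compact under uniform convergence. Since it is also closed under taking maxima, it has a largest element, which we denote by $g_s$.

\begin{lemma}\label{lem:continuity}
For all $s,s'\in P$, we have $\sup|g_s-g_{s'}|\leq\sup|\rho_s-\rho_{s'}|$.
\end{lemma}

\begin{proof}
Let $\varepsilon>\sup|\rho_s-\rho_{s'}|$ and $w:=\max\{g_s-\varepsilon,\rho_{s'}\}$. Then $w$ satisfies (A1) and (A3) for $s'$. It is $\C$-subharmonic on $\{\rho_s<1\}\cap\{\rho_{s'}<1\}$. On $\{\rho_s>0\}$ we have $g_s=\rho_s$, and hence $w=\rho_{s'}$. So (A2) holds as well, and $g_{s'}\geq w\geq g_s-\varepsilon$. The claim follows by symmetry.
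\end{proof}

Choose $b>0$ so that $b|x|<1$ on every $K_s$, and then $r\in(0,b/L]$ so that $\rho_s<-1$ on $\overline B_r$ for every $s$. For the remainder of this section and the next, we fix $s$ and omit it from the notation.

\begin{lemma}\label{lem:ends}
The function $g$ has the following properties.
\begin{enumerate}
\item $g(0)=-1$ and $g(x)\geq-1+b|x|$ on $K$.
\item If $0<|x|\leq r$ and $\xi\in\partial g(x)$, then $\xi\cdot x>0$.
\item $g<0$ in $\interior K$. If $x\in M$ and $\xi\in\partial g(x)$, then $\xi\cdot\nu(x)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\max\{\rho,-1+b|x|\}$ on $K$ agrees with $\rho$ near $M$. Extended by $\rho$, it belongs to $\mathcal A$. This proves (1). For $x$ and $\xi$ as in (2), we then have
\[
\xi\cdot x\geq g(x)-g(0)-\tfrac L2|x|^2\geq b|x|-\tfrac L2|x|^2>0\,.
\]

In the connected set $\interior K$, the function $g$ is subharmonic, non-positive and not identically zero. Hence it is negative there. If $x\in M$, then $g(x)=0$ and Hopf's lemma provides $c>0$ such that $g(x-t\nu)\leq-ct$ for small $t>0$. On the other hand, $g(x-t\nu)\geq-t\,\xi\cdot\nu-\frac L2t^2$ for $\xi\in\partial g(x)$. So $\xi\cdot\nu\geq c$.
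\end{proof}

Maximality gives a minimum principle for $g$ minus any affine function.

\begin{lemma}\label{lem:nomin}
Let $O$ be an open set with $\overline O\subset\interior K\setminus\{0\}$, and let $\ell$ be an affine function satisfying $\ell\leq g$ on $\overline O$ and $\ell<g$ on $\partial O$. Then $\ell<g$ in $O$.
\end{lemma}

\begin{proof}
Choose $\varepsilon>0$ so that $\ell+\varepsilon<g$ on $\partial O$ and $g+\varepsilon<0$ on $\overline O$. The function which equals $\max\{g,\ell+\varepsilon\}$ in $O$ and $g$ elsewhere belongs to $\mathcal A$. Hence $\ell+\varepsilon\leq g$ in $O$.
\end{proof}

\section{Absence of critical points}\label{sec:nocrit}

The next proposition is the heart of the paper.

\begin{proposition}\label{prop:nocrit}
If $x\in K\setminus\{0\}$, then $0\notin\partial g(x)$.
\end{proposition}

We work with the Moreau envelope (cf. \cite{LaLi})
\[
v(x):=\min_{y}\Big\{g(y)+\frac{|x-y|^2}{2\tau}\Big\}\,,\qquad0<\tau\leq\frac1{3L}\,.
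\]
The function $\Phi(y):=\tau g(y)+\frac12|y|^2$ is uniformly convex, and $\tau v(x)=\frac12|x|^2-\Phi^*(x)$, where $\Phi^*$ is its Legendre transform. Consequently $v\in C^{1,1}(\R^N)$, the minimum is attained exactly at $y=x-\tau\nabla v(x)$, and
\begin{equation}\label{eq:moreau}
\nabla v(x)=\xi\qquad\Longleftrightarrow\qquad\xi\in\partial g(x-\tau\xi)\,.
\end{equation}
In particular, $|\nabla v|\leq L'$. Moreover $v\leq g$, with equality at the critical points of $v$, and these are precisely the points at which $0\in\partial g$.

By \eqref{eq:closed}, \eqref{eq:moreau} and Lemma \ref{lem:ends}, we can fix $\tau$ so small that
\begin{equation}\label{eq:outward}
\nabla v\cdot\nu>0\ \text{ on }M\qquad\text{and}\qquad\nabla v\cdot x>0\ \text{ on }\partial B_r\,.
\end{equation}
We also require that $\rho<\frac12$ within distance $2\tau L'$ of $K$. A weakened form of two-convexity then passes from $g$ to $v$.

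\begin{lemma}\label{lem:index}
At every point of $K$ at which $\nabla v$ is differentiable,
\[
\lambda_1(D^2v)+2\lambda_2(D^2v)\geq0\,.
\]
\end{lemma}

\begin{proof}
Let $v_\varepsilon$ be the Moreau envelope of $g_\varepsilon:=g*\phi_\varepsilon$. It is smooth and converges uniformly to $v$ as $\varepsilon\to0$. Its Hessian at $x$ has eigenvalues $\mu_i=\lambda_i/(1+\tau\lambda_i)$, where the $\lambda_i\geq-L$ are the eigenvalues of $D^2g_\varepsilon$ at $x-\tau\nabla v_\varepsilon(x)$. If $x$ is within distance $\tau L'$ of $K$ and $\varepsilon$ is small, then $\lambda_1+\lambda_2\geq0$ by (A2) and \eqref{eq:twoconvex}. When $\lambda_1<0$, the bound $\tau|\lambda_1|\leq\frac13$ gives
\[
\mu_1\geq-\tfrac32|\lambda_1|\qquad\text{and}\qquad\mu_2\geq\frac{|\lambda_1|}{1+\tau|\lambda_1|}\geq\tfrac34|\lambda_1|\,.
\]
So $\mu_1+2\mu_2\geq0$. This is also true when $\lambda_1\geq0$.

Now let $\nabla v$ be differentiable at $x_0\in K$, let $T$ be the second order Taylor polynomial of $v$ there, and let $\delta>0$. The function $v-T-\frac\delta2|x-x_0|^2$ has a strict local maximum at $x_0$. Therefore the same function with $v_\varepsilon$ in place of $v$ has local maxima at points $x_\varepsilon\to x_0$, and
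\[
D^2v_\varepsilon(x_\varepsilon)\leq D^2v(x_0)+\delta I\,.
\]
Since $\lambda_1+2\lambda_2$ is a monotone function of the matrix, the claim follows by letting $\delta\to0$.
\end{proof}

Set $\Omega:=\interior K\setminus\overline B_r$. By \eqref{eq:outward}, $\nabla v$ does not vanish on $\partial\Omega$. We can therefore choose $\eta>0$ so small that every $x\in\overline\Omega$ with $|\nabla v(x)|\leq\eta$ is at distance greater than $\tau\eta$ from $\partial\Omega$. Define the open set
\[
U:=\{x\in\Omega:|\nabla v(x)|<\eta\}\,.
\]

\begin{lemma}\label{lem:convex}
The function $v$ is locally convex in $U$.
\end{lemma}

\begin{proof}
Let $x\in U$ be a point at which $\nabla v$ is differentiable. We first claim that $D^2v(x)$ is not positive definite. Put $\xi:=\nabla v(x)$ and $y:=x-\tau\xi$, so that $y\in\Omega$. By the definition of $v$,
\[
g(y')\geq v(y'+\tau\xi)-\tfrac\tau2|\xi|^2\qquad\text{for all }y'\,,
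\]
with equality at $y'=y$. If $D^2v(x)$ were positive definite, it would follow that $g(y')>g(y)+\xi\cdot(y'-y)$ for all $y'\neq y$ near $y$. This contradicts Lemma \ref{lem:nomin}.

If $\lambda_1(D^2v(x))<0$, then all the other eigenvalues are positive by Lemma \ref{lem:index}. So almost every point of $U$ satisfies one of the two alternatives
\begin{equation}\label{eq:dichotomy}
\det D^2v<0\qquad\text{or}\qquad D^2v\geq0\ \text{ and }\ \det D^2v=0\,.
\end{equation}

We now compute the degree of $\nabla v$. By Alexander duality, the region $K$ bounded by the sphere $M$ is acyclic, so $\chi(K)=1$. The Poincar\'e--Hopf theorem and \eqref{eq:outward} give
\[
\deg(\nabla v,\Omega,0)=\chi(K)-\chi(\overline B_r)=0\,.
\]
Let $\psi$ be a continuous function which is positive in $B_\eta$ and vanishes elsewhere. Since $|\nabla v|>\eta$ on $\partial\Omega$, the integral formula for the degree yields
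\[
\int_U\psi(\nabla v)\det D^2v\,dx=\deg(\nabla v,\Omega,0)\int_{B_\eta}\psi=0\,.
\]
(The formula extends from smooth to Lipschitz maps by mollification and dominated convergence.) Thus the first alternative in \eqref{eq:dichotomy} occurs only on a null set. Hence $D^2v\geq0$ almost everywhere in $U$, and $v\in C^{1,1}$ is locally convex there.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nocrit}]
In view of Lemma \ref{lem:ends}, it suffices to show that the compact set
\[
Z:=\{x\in\overline\Omega:\nabla v(x)=0\}\subset U
\]
is empty. Suppose not. Let $c:=\min_Zv$ and $E:=Z\cap\{v=c\}$. By Lemma \ref{lem:convex}, each point of $E$ is a local minimum of $v$. So $v\geq c$ on an open neighbourhood $O'\subset U$ of $E$. Any point of $O'$ at which $v=c$ is again a local minimum, and hence belongs to $E$.

Choose an open set $O$ with $E\subset O\Subset O'$. Then $g\geq v\geq c$ on $\overline O$ and $g\geq v>c$ on $\partial O$, while $g=v=c$ on $E$. This contradicts Lemma \ref{lem:nomin} with $\ell\equiv c$.
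\end{proof}

\section{Foliations by two-convex spheres}\label{sec:foliation}

It remains to smooth the functions $g_s$ without creating critical points.

\begin{proof}[Proof of Theorem \ref{thm:foliation}]
By Lemma \ref{lem:continuity} and \eqref{eq:closed}, the set
\[
\{(s,x,\xi):s\in P,\ x\in K_s,\ \xi\in\partial g_s(x)\}
\]
is compact. Lemma \ref{lem:ends}(3) therefore provides $a\in(0,1)$ such that
\[
\xi\cdot\nabla\rho_s(x)>0\qquad\text{whenever }-a\leq\rho_s(x)\leq0\text{ and }\xi\in\partial g_s(x)\,.
\]
Set $r_0:=br/(4L')$ and $\theta:=\frac18\min\{a,br\}$. Lemma \ref{lem:ends}(1) implies $b\leq L'$, so $r_0<r$. Fix a closed ball $B$ containing every set $\{\rho_s\neq2\}$ in its interior, and define
\[
h_s:=g_s*\phi_\varepsilon+\varepsilon|x|^2\,.
\]
These functions are smooth, and depend continuously on $s$ together with all their derivatives. We claim that, for sufficiently small $\varepsilon>0$ and every $s$,
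\begin{enumerate}
\item[(a)] $|h_s-g_s|<\theta$ on $B$, and $D^2h_s\in\C$ on $K_s$;
\item[(b)] $\nabla h_s\neq0$ on $K_s\setminus B_{r_0}$;
\item[(c)] $\nabla h_s\cdot x>0$ on $\{r_0\leq|x|\leq r\}$;
\item[(d)] $\nabla h_s\cdot\nabla\rho_s>0$ on $\{-a\leq\rho_s\leq0\}$.
\end{enumerate}
Property (a) follows from the uniform Lipschitz bound and (A2). Suppose that (b), (c) or (d) fails at $(s_i,x_i)$ for a sequence $\varepsilon_i\to0$. After passing to a subsequence, $(s_i,x_i)\to(s,x)$ and $\nabla h_{s_i}(x_i)\to\xi$. The $h_{s_i}$ are $L$-semiconvex and converge locally uniformly to $g_s$, so $\xi\in\partial g_s(x)$ by \eqref{eq:closed}. This contradicts Proposition \ref{prop:nocrit}, Lemma \ref{lem:ends}(2) or the choice of $a$, respectively.

Fix such an $\varepsilon$. To modify $h_s$ near the origin, let
\[
q(x):=-1+\frac{br}2+\frac b{4r}|x|^2\,.
\]
Since $-1+b|x|\leq g_s\leq-1+L'|x|$ on $\overline B_r$, we have $g_s-q\geq br/4$ on $\partial B_r$ and $q-g_s\geq br/4$ on $\overline B_{r_0}$. By (a), the function
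\[
\tilde h_s:=\begin{cases}m_\theta(h_s,q)&\text{in }B_r\,,\\ h_s&\text{elsewhere}\end{cases}
\]
is smooth and equals $q$ on $\overline B_{r_0}$. By \eqref{eq:regmax} and (a)--(c), its Hessian lies in $\C$ on $K_s$, and the origin is its only critical point in $K_s$.

To restore the boundary values, set
\[
u_s:=m_\theta\big(\tilde h_s-\tfrac a2,\,2\rho_s\big)\quad\text{on }B\,.
\]
Where $\rho_s\leq-a$, we have $\tilde h_s\geq g_s-\theta\geq\rho_s-\theta$. So $\tilde h_s-\frac a2-2\rho_s\geq\frac a2-\theta>\theta$, and $u_s=\tilde h_s-\frac a2$. Where $\rho_s\geq0$, we have $\tilde h_s=h_s<\rho_s+\theta$. So $u_s=2\rho_s$ there, and we may extend $u_s$ to $\R^N$ by $2\rho_s$. In the remaining region $\{-a\leq\rho_s\leq0\}$, which is disjoint from $\overline B_r$, (d) and \eqref{eq:regmax} give $\nabla u_s\cdot\nabla\rho_s>0$.

This proves (3), and (2) follows from \eqref{eq:regmax}. Finally, $u_s$ is strictly subharmonic on $K_s$ and vanishes on $M_s$, so it is negative in $\interior K_s$. This proves (1).
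\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In the setting of Theorem \ref{thm:foliation}, put $t_0:=c_0+c_1r_0^2<0$. As $u_s$ has no critical points in $K_s\setminus B_{r_0}$, its minimum over this set is attained only on $\partial B_{r_0}$. Hence $\{u_s=t_0\}=\partial B_{r_0}$. The level sets $\{u_s=t\}$, $t_0\leq t\leq0$, are regular and $\Gamma$-convex, and the flow of $\nabla u_s/|\nabla u_s|^2$ carries them onto one another. Therefore
\[
(s,t)\mapsto\{u_s=t\}
\]
is a homotopy in $\mathcal S_\Gamma$ between the given family and a constant one. Taking $P$ to be a point, we see also that every element of $\mathcal S_\Gamma$ bounds a smooth ball.

Now let $s\mapsto M_s$ be any continuous map from $S^k$ to $\mathcal S_\Gamma$, $k\geq0$. The sets $\interior K_s$ form a fibre bundle over $S^k$ with contractible fibres, so there is a continuous section $p_s\in\interior K_s$. The family is homotopic to $M_s-p_s$, and hence to a constant family. Thus $\mathcal S_\Gamma$ is weakly contractible.

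Finally, $\mathcal S_\Gamma$ is an open subset of the metrisable Fr\'echet manifold of embedded spheres \cite[\S44]{KM}. A weak homotopy equivalence between metrisable Fr\'echet manifolds is a homotopy equivalence \cite{Pa}, so $\mathcal S_\Gamma$ is contractible.
\end{proof}

\section{Immersed spheres}\label{sec:immersed}

A \emph{filling} of $X\in\mathcal I_\Gamma$ is a compact, connected $N$-manifold $K$ with $\partial K=S^n$, together with an immersion $G:K\to\R^N$ extending $X$. We give $K$ the flat metric induced by $G$. Considering a point at which $|G|$ is maximal shows that $\partial K$ is $\Gamma$-convex with respect to its outward normal. Two fillings are identified if they differ by a diffeomorphism which fixes $S^n$ pointwise and commutes with the immersions. Such a diffeomorphism is unique when it exists.

We need one result from the surgery theory. Huisken and Sinestrari \cite[Corollary 1.2]{HS09} proved that, for $n\geq3$, every closed two-convex immersed hypersurface of $\R^{n+1}$ bounds an immersed handlebody, that is, a ball with one-handles attached. If the hypersurface is a sphere, then there are no handles. Thus every $X\in\mathcal I_\Gamma$ has a filling with $\chi(K)=1$.

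To choose fillings continuously, we use the following consequence of mean convexity.

\begin{lemma}\label{lem:collar}
Suppose that $X\in\mathcal I_\Gamma$ satisfies $|\kappa_i|<\delta^{-1}$ for all $i$. Then, in any filling, the inward normal exponential map embeds $S^n\times[0,\delta]$.
\end{lemma}

\begin{proof}
Let $d$ be the distance from $\partial K$ to its cut locus, and suppose that $d\leq\delta$. A nearest cut point $x$ is not a focal point. By the usual first variation argument, it is the midpoint of a segment of length $2d$ which meets $\partial K$ orthogonally at both ends.

The inner parallel hypersurfaces at distance $d$ from neighbourhoods of the two ends pass through $x$ with opposite normals. Let $A_1$ and $A_2$ be their second fundamental forms at $x$. Normal segments of length $d$ minimise the distance to $\partial K$, so the points of each parallel hypersurface are at distance at least $d$ from the other piece of $\partial K$. This forces $A_1+A_2\leq0$. But each $A_j$ has trace $\sum_i\kappa_i/(1-d\kappa_i)\geq\sum_i\kappa_i>0$, which is a contradiction.
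\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:immersed}]
The projection $\mathcal E_\Gamma\to\mathcal S_\Gamma$ is a principal $\Diff(S^n)$-bundle \cite[\S44]{KM}, so the first claim follows from Theorem \ref{thm:main} and \cite{Pa}.

Let $n\geq3$. By \cite{Pa} again, it suffices to show that $\mathcal E_\Gamma\subset\mathcal I_\Gamma$ is a weak homotopy equivalence. We do this by deforming any continuous family $X_s\in\mathcal I_\Gamma$, with $s$ in a closed disc $D^k$, into $\mathcal E_\Gamma$, in such a way that embeddings remain embeddings.

\emph{Fillings.} Choose $\delta$ as in Lemma \ref{lem:collar} for all the $X_s$ at once. Given a filling $K$ of $X_s$, attach an outer collar of width $\delta$ to obtain a flat manifold $\hat K$. If $s'$ is close to $s$, then $X_{s'}$ lifts uniquely to an embedding into the two-sided collar which is close to the inclusion of $\partial K$. The lift bounds a filling of $X_{s'}$. By Lemma \ref{lem:collar}, the required closeness of $s'$ to $s$ does not depend on the filling.

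This construction gives bijections between the sets of fillings of nearby immersions, and these bijections are compatible with composition. So the fillings form a covering space of $D^k$. Choose a section $(K_s,G_s)$ through a filling with Euler characteristic one. Near any $s_0$, the $K_s$ are then continuously varying smooth domains in the fixed flat manifold $\hat K_{s_0}$, and $\chi(K_s)=1$ for all $s$. As $D^k$ is contractible, there is a continuous section $p_s\in\interior K_s$. After translating the immersions, we may assume that $G_s(p_s)=0$.

\emph{Foliations.} The proof of Theorem \ref{thm:foliation} now applies with $\hat K_s$ in place of $\R^N$ and $p_s$ in place of the origin, subject to the following conventions.
\begin{itemize}
\item[--] Derivatives, semiconvexity and affine functions refer to the flat charts given by $G_s$. Mollifications and Moreau envelopes are computed in flat balls of a fixed small radius. The functions $\rho_s$ are chosen to equal $2$ outside a thin neighbourhood of $K_s$.
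\item[--] The convex functions $|x|$ and $|x|^2$ are replaced by $|G_s|$ and $|G_s|^2$. For small $r$, the ball $B_r$ is replaced by the metric ball about $p_s$.
\item[--] Lemma \ref{lem:continuity} is applied to nearby parameters inside a fixed $\hat K_{s_0}$. There $p_s=p_{s_0}$, since both points are mapped to the origin.
\item[--] In Lemma \ref{lem:convex}, $\nabla v$ is regarded as a map to $\R^N$ by means of $dG_s$. Its degree is again $\chi(K_s)-1=0$.
\end{itemize}
All the remaining steps are local or use only the compactness and connectedness of $K_s$.

We obtain functions $u_s$ on $K_s$ with the properties listed in Theorem \ref{thm:foliation}. Flow $\partial K_s$ along $-\nabla u_s/|\nabla u_s|^2$ for time $|t_0|$, where $t_0=c_0+c_1r_0^2$, and compose with $G_s$. This is a homotopy in $\mathcal I_\Gamma$ from $X_s$ to a family of parametrisations of $\partial B_{r_0}$.

\emph{Embeddings are preserved.} Suppose that $X_s$ is an embedding. The number of preimages under $G_s$ of a point not on $X_s(S^n)$ is the winding number of $X_s$ about that point, up to sign. It is therefore one inside $X_s(S^n)$ and zero outside. Since $G_s$ is an open map on $\interior K_s$, it follows that $G_s$ is injective. The homotopy of $X_s$ thus consists of embeddings, which completes the proof.
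\end{proof}

\begin{thebibliography}{99}

\bibitem{An94} B.~Andrews, Contraction of convex hypersurfaces in Euclidean space, \emph{Calc. Var. Partial Differential Equations} 2 (1994).

\bibitem{BK} R.~Bamler and B.~Kleiner, Ricci flow and contractibility of spaces of metrics, arXiv:1909.08710.

\bibitem{BH16} S.~Brendle and G.~Huisken, Mean curvature flow with surgery of mean convex surfaces in $\R^3$, \emph{Invent. Math.} 203 (2016).

\bibitem{BH17} S.~Brendle and G.~Huisken, A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds, \emph{Invent. Math.} 210 (2017).

\bibitem{BHH} R.~Buzano, R.~Haslhofer and O.~Hershkovits, The moduli space of two-convex embedded spheres, \emph{J. Differential Geom.} 118 (2021).

\bibitem{BHHtori} R.~Buzano, R.~Haslhofer and O.~Hershkovits, The moduli space of two-convex embedded tori, \emph{Int. Math. Res. Not.} (2019).

\bibitem{CLV} A.~Cogo, S.~Lynch and O.~Vi\v{c}\'anek Mart\'inez, Rotational symmetry of ancient solutions to fully nonlinear curvature flows, arXiv:2310.08301.

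\bibitem{Da} C.~Davis, All convex invariant functions of hermitian matrices, \emph{Arch. Math.} 8 (1957).

\bibitem{HL} F.~R.~Harvey and H.~B.~Lawson, $p$-convexity, $p$-plurisubharmonicity and the Levi problem, \emph{Indiana Univ. Math. J.} 62 (2013).

\bibitem{HKe} R.~Haslhofer and D.~Ketover, Minimal 2-spheres in 3-spheres, \emph{Duke Math. J.} 168 (2019).

\bibitem{HK17} R.~Haslhofer and B.~Kleiner, Mean curvature flow with surgery, \emph{Duke Math. J.} 166 (2017).

\bibitem{Hat} A.~Hatcher, A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$, \emph{Ann. of Math.} 117 (1983).

\bibitem{Hu84} G.~Huisken, Flow by mean curvature of convex surfaces into spheres, \emph{J. Differential Geom.} 20 (1984).

\bibitem{HS09} G.~Huisken and C.~Sinestrari, Mean curvature flow with surgeries of two-convex hypersurfaces, \emph{Invent. Math.} 175 (2009).

\bibitem{Kl} M.~Klimek, Extremal plurisubharmonic functions and invariant pseudodistances, \emph{Bull. Soc. Math. France} 113 (1985).

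\bibitem{KM} A.~Kriegl and P.~Michor, \emph{The convenient setting of global analysis}, Amer. Math. Soc., 1997.

\bibitem{LL} M.~Langford and S.~Lynch, Sharp one-sided curvature estimates for fully nonlinear curvature flows and applications to ancient solutions, \emph{J. Reine Angew. Math.} 765 (2020); arXiv:1704.03802.

\bibitem{LaLi} J.-M.~Lasry and P.-L.~Lions, A remark on regularization in Hilbert spaces, \emph{Israel J. Math.} 55 (1986).

\bibitem{Le} L.~Lempert, La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule, \emph{Bull. Soc. Math. France} 109 (1981).

\bibitem{Ma} F.~C.~Marques, Deforming three-manifolds with positive scalar curvature, \emph{Ann. of Math.} 176 (2012).

\bibitem{Pa} R.~Palais, Homotopy theory of infinite dimensional manifolds, \emph{Topology} 5 (1966).

\bibitem{Sha} J.-P.~Sha, $p$-convex Riemannian manifolds, \emph{Invent. Math.} 83 (1986).

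\bibitem{Wu} H.~Wu, Manifolds of partially positive curvature, \emph{Indiana Univ. Math. J.} 36 (1987).

\end{thebibliography}

\end{document}
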